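\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\nsop}{\mathrm{NSOP}}
\newcommand{\sop}{\mathrm{SOP}}
\newcommand{\pac}{\mathrm{PAC}}
\newcommand{\xf}{\mathrm{XF}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\br}{\operatorname{Br}}
\newcommand{\Chara}{\operatorname{Char}}
\newcommand{\acl}{\operatorname{acl}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ov}{\overline}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Kk}{\mathbb{K}}
\newcommand{\mm}{\mathfrak{m}}

\title{Galois groups and rational points of $\nsop_4$ fields}
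\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a large field whose theory is $\nsop_4$.
We show that every finite extension of $K$ has trivial Brauer group, so $K$ has the absolute Galois group of a $\pac$ field.
Pillay and Walsberg obtained the latter conclusion for large simple fields; the vanishing of the Brauer group is new even for these when $K$ is imperfect.
In our generality $K$ itself need not be $\pac$: we give a large $\nsop_1$ field which is not $\pac$, refuting a conjecture of Johnson and Ye on curve-excluding fields.
On the other hand, we prove the conjecture that infinite simple fields are bounded $\pac$ for all measurable fields, without assuming largeness.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a field and $\Gal(K)$ its absolute Galois group.
Following Pop~\cite{pop}, $K$ is \textbf{large} if every $K$-curve having a smooth $K$-point has infinitely many.
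It is \textbf{virtually large} if it has a large finite extension, \textbf{bounded} if it has finitely many separable extensions of each degree, and $\pac$ if every geometrically integral $K$-variety has a $K$-point.
Our starting point is a well-known conjecture.

\begin{conjecture}\label{conj}
An infinite field with simple theory is bounded and $\pac$.
\end{conjecture}

Pillay and Walsberg~\cite{PW} proved that if $K$ is large and simple then $K$ is bounded and $\Gal(K)$ is projective.
Their main theorem follows: $\Gal(K)$ is the absolute Galois group of a bounded $\pac$ field.
Kaplan, Matthews, and Walsberg~\cite{KMW} recently extended boundedness to virtually large rosy fields.
The proof of projectivity, however, goes through both boundedness and the theory of generic types in simple groups from~\cite{PSW}.
We show that neither is needed.

For $n\ge 3$ a theory is $\nsop_n$ if every definable relation on tuples which has an infinite chain also has an $n$-cycle~\cite{shelah}.
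We have
\[
\text{simple}\ \Rightarrow\ \nsop_1\ \Rightarrow\ \nsop_3\ \Rightarrow\ \nsop_4\ \Rightarrow\ \nsop_5\ \Rightarrow\cdots.
\]

\begin{theorem}\label{thm:main}
If $K$ is virtually large and $\nsop_4$ then $\Gal(K)$ is projective.
Hence $\Gal(K)\cong\Gal(L)$ for a $\pac$ field $L$ of the same characteristic.
If $K$ is moreover rosy then $L$ is bounded.
\end{theorem}

Simple theories are rosy, so this contains the main theorem of~\cite{PW}.
The last sentence comes from~\cite{KMW}, and it needs some extra hypothesis since there are unbounded $\nsop_1$ $\pac$ fields~\cite[Corollary 6.2]{CR}.
We deduce Theorem~\ref{thm:main} from the following.

\begin{theorem}\label{thm:brauer}
If $K$ is large and $\nsop_4$ then every finite extension of $K$ has trivial Brauer group.
In particular every Severi--Brauer variety over $K$ has a $K$-point.
\end{theorem}

This was known for supersimple fields~\cite{PSW} and for perfect large simple fields~\cite{PW}.
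The case of imperfect large simple fields was left open in~\cite{PW}.
The method gives something at every level of the hierarchy.

\begin{theorem}\label{thm:diag}
Suppose that $K$ is large and $\nsop_n$, where $n\ge3$.
\begin{enumerate}
\item If $m\ge1$ is invertible in $K$ and $\alpha_1,\ldots,\alpha_n\in K^*$, then $\alpha_1x_1^m+\cdots+\alpha_nx_n^m=0$ has a solution in $(K^*)^n$.
\item If $n\le 2^k$ then $\Gal(K)$ has cohomological dimension at most $k-1$.
\end{enumerate}
\end{theorem}

The natural strengthening of Theorem~\ref{thm:main} is that a large $\nsop_4$ field is itself $\pac$.
Johnson and Ye~\cite{JY} showed that this fails, using their curve-excluding fields, which are $\nsop_4$.
They showed that some of these have $\sop_3$ and conjectured that all do.
This left open whether large $\nsop_3$ fields, or at least large $\nsop_1$ fields, are $\pac$; as noted in~\cite{PW}, the $\nsop_1$ fields known at the time were all $\pac$.
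We show that the answer is negative.

\begin{theorem}\label{thm:counter}
There is a large $\nsop_1$ field of characteristic zero over which the genus two curve $y^2=-(x^6+x^2+1)$ has no point.
There is also an infinite $\nsop_1$ field which is not large.
\end{theorem}

Both examples are curve-excluding fields, so the conjecture of~\cite{JY} is false.
They are not simple.
They do show that Conjecture~\ref{conj} cannot be proved from largeness and the independence theorem in the form shared by all $\nsop_1$ theories.

Our last result proves Conjecture~\ref{conj} for an important class of simple fields.
The \textbf{measurable} structures of Macpherson and Steinhorn~\cite{MS} are supersimple structures whose definable sets have a dimension and a measure satisfying Fubini's theorem.
Scanlon showed that an infinite measurable field is perfect with absolute Galois group $\widehat\Zz$, leaving the question of whether it is $\pac$, see~\cite{MS,EM}.

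\begin{theorem}\label{thm:meas}
Every infinite field definable in a measurable structure is $\pac$, and is therefore pseudofinite.
\end{theorem}

We do not settle Conjecture~\ref{conj} for all large simple fields, and we do not know whether $4$ is the best possible index in Theorem~\ref{thm:main}.

\section{Large fields and thick sets}

\subsection{Conventions}
``Definable'' allows parameters.
We write $P_m$ for the group of $m$th powers in $K^*$.
In characteristic $p$ we let $\wp(x)=x^p-x$.
An algebraic closure of a field $F$ is denoted $\ov F$, and juxtaposition of fields denotes the compositum.
A chain for a formula $\psi(x,y)$ is a sequence $(a_i)_{i<\omega}$ with $\psi(a_i,a_j)$ whenever $i<j$.
An $n$-cycle is a sequence $(a_i)_{i\in\Zz/n}$ with $\psi(a_i,a_{i+1})$ for all $i$.
The property $\nsop_n$ passes to interpretable structures, and so to finite field extensions.

\subsection{Largeness}
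We need only the following, see \cite{pop} and \cite[Section 2.2]{PW}.

\begin{fact}\label{fact:large}
$K$ is large if and only if it is existentially closed in $K((t))$.
Largeness is inherited by algebraic extensions.
\end{fact}

\subsection{Thick sets}
As in Ramsey theory, a subset of a commutative group $G$ is \textbf{thick} if it contains a translate of every finite subset of $G$.
Lemma~\ref{lem:thick} replaces the theory of generics.
Dittmann's appendix to~\cite{PW} also builds chains from largeness, and uses a valuation to rule out cycles.
We use the cycles to solve equations.

\begin{lemma}\label{lem:thick}
Let $G$ be a commutative group definable in an $\nsop_n$ structure and let $X_1,\ldots,X_n\subseteq G$ be definable and thick.
Then there are $x_i\in X_i$ with $x_1\cdots x_n=1$.
\end{lemma}

\begin{proof}
Index the coordinates of $a\in G^n$ as $a(i)$, $i\in\Zz/n$.
Let $\psi(a,b)$ say that $b(i+1)/a(i)\in X_i$ for all $i$.
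Given $a_0,\ldots,a_{r-1}\in G^n$, thickness of $X_i$ lets us choose $a_r(i+1)$ so that $a_r(i+1)/a_j(i)\in X_i$ for all $j<r$.
Thus $\psi$ has an infinite chain, and hence an $n$-cycle $(b_i)_{i\in\Zz/n}$.
Take $x_i=b_{i+1}(i+1)/b_i(i)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:diag}(1)]
Let $F\subseteq K$ be finite.
By Hensel's lemma $t^{-m}+f=t^{-m}(1+ft^m)$ is a nonzero $m$th power in $K((t))$ for each $f\in F$.
By Fact~\ref{fact:large} there is $x\in K$ with $x+F\subseteq P_m$.
So $P_m$ is thick in $(K,+)$, and so is each $\alpha_iP_m$.
Apply Lemma~\ref{lem:thick}.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:brauer}}

The passage from diagonal equations to norms in Case 1 below follows~\cite{PSW}.
Case 2 handles the $p$-part of the Brauer group.

\begin{proposition}\label{prop:norm}
Suppose that $K$ is large and $\nsop_4$ and that $L/K$ is cyclic of prime degree $p$.
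If $p\ne\Chara(K)$, suppose that $K$ contains the $p$th roots of unity.
Then the norm $L^*\to K^*$ is surjective.
\end{proposition}

\begin{proof}
Let $N$ be the image of the norm, so $P_p\subseteq N$.
Fix $\beta\in K^*$.

\smallskip\noindent
\emph{Case 1: $p\neq\Chara(K)$.}
Write $L=K(\theta)$ with $\theta^p=a\in K$.
Theorem~\ref{thm:diag}(1) gives $x,y,z,w\in K^*$ with $x^p-ay^p=\beta(z^p-aw^p)$.
Then $\beta$ is the norm of $(x-\theta y)/(z-\theta w)$.

\smallskip\noindent
\emph{Case 2: $p=\Chara(K)$.}
Write $L=K(\theta)$ with $\wp(\theta)=a\in K$.
For $x\in K$ the norm of $\theta+x$ is $a+\wp(x)$, so $a+\wp(K)\subseteq N$.
Let
\[
W=\{x\in K\setminus\{0,1\} : ax/(1-x)\in\wp(K)\}.
\]
For $x,y\in W$ the elements
\[
\frac{a}{1-x}=a+\frac{ax}{1-x},\qquad
\frac{a(1-xy)}{(1-x)(1-y)}=a+\frac{ax}{1-x}+\frac{ay}{1-y}
\]
lie in $a+\wp(K)$, hence in $N$.
As $a\in N$, we obtain first $1-x,1-y\in N$ and then
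\begin{equation}\label{eq:W}
1-xy\in N\quad\text{for all } x,y\in W.
\end{equation}

For $\lambda\in K^*$ let $W_\lambda=\{x\in P_p:\lambda x\in W\}$.
This set is thick in the group $P_p$.
Indeed, let $F\subseteq P_p$ be finite.
For $f\in F$ and $x=\lambda ft^p$ we have $ax/(1-x)\in tK[[t]]$, and $tK[[t]]\subseteq\wp(K((t)))$ by Hensel's lemma.
So Fact~\ref{fact:large} gives $s\in K^*$ with $s^pF\subseteq W_\lambda$.

By Lemma~\ref{lem:thick} there are $x_1\in W_\beta$, $x_2,x_3\in W_1$, and $x_4\in W_{1/\beta}$ with product $1$.
Put $u=(\beta x_1)x_2$, so that $u^{-1}=x_3(\beta^{-1}x_4)$.
By \eqref{eq:W} both $1-u$ and $1-u^{-1}$ are in $N$, and so is their quotient $-u$.
Since $-1,x_1,x_2\in P_p$, we get $\beta\in N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:brauer}]
The hypotheses pass to finite extensions, so it is enough to show $\br K=0$.
Suppose $\xi\in\br K$ has prime order $p$.
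Let $E/K$ be a finite Galois extension which splits $\xi$ and contains all $p$th roots of unity of $\ov K$.
Let $K'$ be the fixed field of a Sylow $p$-subgroup of $\Gal(E/K)$.
Then $\xi$ is nonzero over $K'$, these roots of unity lie in $K'$, and $E/K'$ is a tower of cyclic extensions of degree $p$.
At some step $L/F$ of the tower $\xi_F$ is a nonzero element of $\br(L/F)\cong F^*/N_{L/F}(L^*)$.
This contradicts Proposition~\ref{prop:norm} for $F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $F$ be a large finite extension of $K$.
By Theorem~\ref{thm:brauer} and \cite[II.3.1]{serre-gc}, $\Gal(F)$ has cohomological dimension at most $1$.
Formally real fields have $\sop_n$ for all $n\geq3$ \cite[Appendix A]{PW}, so $\Gal(K)$ is torsion-free by the Artin--Schreier theorem.
A torsion-free profinite group has the same cohomological dimension as its open subgroups~\cite{serre-cd}.
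So $\Gal(K)$ has cohomological dimension at most $1$, which means that it is projective.
Lubotzky and van den Dries proved that every projective group is the absolute Galois group of a $\pac$ extension of any given field \cite[Corollary 23.1.2]{FJ}.
Finally, virtually large rosy fields are bounded~\cite{KMW}.
\end{proof}

\section{Proof of Theorem~\ref{thm:counter}}

In this section all fields have characteristic zero.

\subsection{Curve-excluding fields}
Fix a smooth projective geometrically integral curve $X$ of genus at least two over a field $K_0$.
Let $X^\circ\subseteq X$ be a nonempty open subvariety with $X^\circ(K_0)=\emptyset$.
Fact~\ref{fact:JY} is in \cite[Section 1.2 and Proposition 2.5]{JY}.

\begin{fact}\label{fact:JY}
The theory of fields $F\supseteq K_0$ with $X^\circ(F)=\emptyset$ has a model companion, which we denote $\xf$.
\begin{enumerate}
\item A $K_0$-isomorphism between relatively algebraically closed subfields of models of $\xf$ is elementary, and $\acl$ is relative algebraic closure over $K_0$.
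\item Every $F\supseteq K_0$ with $X^\circ(F)=\emptyset$ is relatively algebraically closed in a model of $\xf$.
\item A model $M$ of $\xf$ is large if and only if $X(M)=\emptyset$.
\end{enumerate}
\end{fact}

Here (1) restates their quantifier elimination.
Item (2) is their existence theorem for completions, applied over the base field $F$; the axioms of $\xf$ do not depend on the base field.

Say that $X$ is \textbf{non-Fermat} if over $\ov{K_0}$ it receives no nonconstant morphism from any curve $u^N+v^N=w^N$.
By specialization the same then holds over every extension of $\ov{K_0}$.

\begin{theorem}\label{thm:nsop1}
If $X$ is non-Fermat then every completion of $\xf$ is $\nsop_1$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:counter} from Theorem~\ref{thm:nsop1}]
Let $X_\pm$ be the smooth projective model over $\Qq$ of $y^2=\pm(x^6+x^2+1)$.
Over $\ov\Qq$ both curves map onto the elliptic curve $y^2=u^3+u+1$.
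Its $j$-invariant $6912/31$ is not an integer, so it has no complex multiplication.
Every simple factor of a Fermat Jacobian has complex multiplication~\cite{KR}, so $X_\pm$ are non-Fermat.
As $X_-$ has no real points we may take $X^\circ=X_-$, and the models of $\xf$ are large and not $\pac$.
The set $X_+(\Qq)$ contains $(0,1)$ and is finite by Faltings' theorem.
With $X^\circ=X_+\setminus X_+(\Qq)$ the models of $\xf$ are not large.
\end{proof}

\subsection{Points over a compositum of three fields}
Let $k\supseteq K_0$ be algebraically closed and let $A,B,C$ be algebraically closed extensions of $k$, algebraically independent over $k$.
Put
\[
\Omega=\ov{AB}\,\ov{BC}\,\ov{AC},\qquad G_{AC}=\Gal(\ov{AC}/AC),
\]
and define $G_{AB},G_{BC}$ similarly.
We use the standard identity $\ov{AC}\cap\ov{AB}\,\ov{BC}=AC$.
To see it, write an element of the intersection in terms of elements algebraic over $AB$ and $BC$, and replace the parameters from $B$ by parameters from $k$.
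This is possible because the algebraically closed field type of $B$ over $\ov{AC}$ is finitely satisfiable in $k$.
It follows that
\begin{equation}\label{eq:prod}
\Gal(\Omega/ABC)=G_{AB}\times G_{BC}\times G_{AC}.
\end{equation}

\begin{proposition}\label{prop:triangle}
If $X$ is non-Fermat then $X(\Omega)=X(\ov{AB})\cup X(\ov{BC})\cup X(\ov{AC})$.
\end{proposition}

We first suppose that $A,B,C$ are algebraic closures of $k(a),k(b),k(c)$, with $a,b,c$ transcendental.
Given $\alpha\in A\setminus k$, put $s=c-\alpha$ and embed $\ov{AC}$ over $A(c)$ into the field of Puiseux series in $s$ over $A$.
Reduction modulo $s$ is injective on $k[c]$, so $C\subseteq A[[s]]$ by Hensel's lemma.
Hence the automorphisms of the Puiseux field over $A((s))$ restrict to elements of $G_{AC}$.
Call the elements obtained in this way, for any $\alpha$ and any embedding, \textbf{moving inertia}.
They generate a dense subgroup of $G_{AC}$.
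Indeed, a finite extension of $A(c)$ fixed by all of them is unramified outside $\Pp^1(k)$.
In characteristic zero such a cover is defined over $k$ \cite[XIII.4.6]{SGA1}, so the extension lies in $AC$.

Let $J$ be the Jacobian of $X$.

\begin{lemma}\label{lem:rigid}
Suppose that $X$ is non-Fermat, $x\in X(\Omega)$, and $\gamma\in G_{AC}$ is moving inertia.
Then $\Delta=[\gamma x-x]\in J(\Omega)$ lies in $J(\ov{AC})$.
\end{lemma}

\begin{proof}
Choose a finite Galois extension $E/AC$ and smooth projective curves $T$ over $A$ and $S$ over $C$, each finite over the $b$-line, such that $x$ is defined over $E\cdot A(T)\cdot C(S)$.
Let $F_0=A(T)\,C(S)$.
By the identity above, $AC$ is algebraically closed in $F_0$.
So $F_0$ is the function field of a geometrically irreducible component of $T\times_{\Pp^1}S$ over $AC$.
The points $x$ and $\gamma x$ are rational maps from this component to $X$, defined over $E$.
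We show that their difference is constant.

Use the embedding which defines $\gamma$.
For some $e$ we have $E\subseteq A((\pi))$, where $\pi^e=s$.
The ring $R=A[[\pi]]$ contains $A$ and $C$, and $\gamma$ acts on it, trivially on $A$, on $C$, and on the residue field.
Let $Z$ be the normalization of the closure of our component in
\[
Z'=T_R\times_{\Pp^1_R}S_R.
\]
At the generic points of its special fibre, $Z'$ is \'etale over $\Pp^1_R$.
Moreover $\gamma$ acts trivially on this fibre.
So $x$ and $\gamma x$ have the same restriction to each component of the special fibre of $Z$.

We next describe the singularities of $Z$.
At a closed point, $Z'$ is smooth over $R$ unless both $T_R$ and $S_R$ ramify over $\Pp^1_R$ there.
In that case its completed local ring is
\[
R[[y,z]]/(y^m-z^n-\varpi),
\]
where $\varpi\in\pi R$ is the difference of the two branch points in the coordinate $b$ or $1/b$.
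If $\varpi=0$ then the normalization is smooth over $R$.
Otherwise $\varpi=\pi_1^{\,l}$ for a uniformizer $\pi_1$ of $R$.
We then have the normal singularity $y^m-z^n=\pi_1^{\,l}$.
It is finitely covered by the completed cone $u^N-v^N=w^N$, where $N=mnl$.

Let $\widetilde Z\to Z$ be a resolution on which $x$ and $\gamma x$ are morphisms.
We claim that each exceptional curve is dominated by a Fermat curve, where $\Pp^1$ counts as the case $N=1$.
An exceptional curve over a regular point is rational.
For one over a singular point, extend its valuation to the cone.
The blow-up of the cone at its vertex is regular, and its exceptional curve is a Fermat curve.
The extended valuation either belongs to this curve, or is centred at a closed point of the blow-up and so has rational residue field.
This proves the claim.

As $X$ is non-Fermat, $x$ and $\gamma x$ contract every exceptional curve.
So $\Delta\colon\widetilde Z\to J$ is constant on every component of the special fibre.
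The pullback of an ample line bundle on $J$ then has degree zero on the special fibre, hence on the generic fibre.
Therefore $\Delta$ is constant on the generic fibre.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:triangle}]
Suppose that $x\in X(\Omega)$ lies in none of the three sets.
Choose transcendence bases of $A,B,C$ over $k$.
There is a least subset of their union over which (together with $k$) $x$ is algebraic, and it contains elements $a,b,c$ from the three bases respectively.
Replace $k$ by the algebraic closure $k'$ of the field generated over $k$ by all other basis elements, and $A,B,C$ by $\ov{k'(a)},\ov{k'(b)},\ov{k'(c)}$.
Then $x$ is still a counterexample, and Lemma~\ref{lem:rigid} applies.

As the genus is at least two, the difference map $X\times X\to J$ has finite fibres away from the diagonal.
So if $\gamma x\ne x$ for some moving inertia $\gamma$, then $x$ is algebraic over the field of definition of $\Delta$, and $x\in X(\ov{AC})$.
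This is excluded, so $G_{AC}$ fixes $x$.
By symmetry and \eqref{eq:prod}, $x\in X(ABC)$.
Thus $x$ is a rational map to $X$ from a product of three curves over $k$.
A nonconstant map from a fixed curve to $X$ has no deformations, so $x$ factors through one of the projections.
Then $x$ is defined over $A$, $B$, or $C$, a contradiction.
\end{proof}

\subsection{Amalgamation}
We use the criterion of Chernikov and Ramsey \cite[Theorem 5.7]{CR}.

\begin{fact}\label{fact:CR}
A complete theory is $\nsop_1$ if the following holds in a monster model.
Whenever $M$ is a small model, $b_0c_0\equiv_Mb_1c_1$, and the types $\tp(c_1/Mc_0)$, $\tp(c_0/Mb_0)$, $\tp(c_1/Mb_1)$ are finitely satisfiable in $M$, there is $b$ with $bc_0\equiv_Mbc_1\equiv_Mb_0c_0$.
\end{fact}

The Galois-theoretic part of what follows is modelled on Chatzidakis's analysis of $\omega$-free $\pac$ fields~\cite{zoe}.
Let $\Kk$ be a monster model of $\xf$ and $M\prec\Kk$ a small model.

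\begin{lemma}\label{lem:coheir}
Suppose $\tp(a/Mb)$ is finitely satisfiable in $M$, and let $A=\acl(Ma)$, $B=\acl(Mb)$.
Then $A,B$ are algebraically independent over $M$, and the restriction map
\[
\Gal(\acl(AB))\to\Gal(A)\times_{\Gal(M)}\Gal(B)
\]
is surjective.
\end{lemma}

\begin{proof}
Finite satisfiability in a model passes to algebraic closures, so $\tp(A/B)$ is finitely satisfiable in $M$.
In particular $A$ and $B$ are linearly disjoint over $M$.
The group $\Gal(\Kk)$ surjects onto each of $\Gal(A)$ and $\Gal(B)$.
By Goursat's lemma it is enough to show $\Kk\ov A\cap\Kk\ov B=\Kk\ov M$.
Let $L/\Kk$ be a finite Galois extension inside the intersection.
Then $L\cong\Kk[t]/(f)\cong\Kk[t]/(g)$ for monic $f\in A[t]$ and $g\in B[t]$.
The existence of the second isomorphism is a first-order condition on the coefficients.
So we may replace $f$ by a polynomial over $M$, and $L\subseteq\Kk\ov M$.
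\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nsop1}]
Take $M,b_i,c_i$ as in Fact~\ref{fact:CR}.
Let $B=\acl(Mc_0)$, $C=\acl(Mc_1)$, $A_i=\acl(Mb_i)$, and $F_{BC}=\acl(BC)$.
There is an $M$-isomorphism $A_0\to A_1$ taking $b_0$ to $b_1$.
In a big algebraically closed field choose a copy $A$ of $A_0$ over $M$ which is algebraically independent from $BC$ over $M$, and let $b\in A$ correspond to $b_0$.
The fields $A_i$ are regular over $M$, so the isomorphisms $A_i\to A$ extend to
\[
\varphi_0\colon\ov{A_0B}\to\ov{AB},\qquad \varphi_1\colon\ov{A_1C}\to\ov{AC},
\]
fixing $\ov B$ and $\ov C$ respectively.
Let $F_{AB}=\varphi_0(\acl(A_0B))$, $F_{AC}=\varphi_1(\acl(A_1C))$, and $F=F_{AB}F_{BC}F_{AC}$.
Then $F$ lies in the field $\Omega$ formed from $\ov A,\ov B,\ov C$ over $k=\ov M$.

We claim that $F\cap\ov{AB}=F_{AB}$.
Fix $\sigma\in\Gal(F_{AB})$, with restrictions $\sigma_A,\sigma_B$ to $\ov A,\ov B$.
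Choose $\sigma_C\in\Gal(C)$ agreeing with $\sigma$ on $\ov M$.
By Lemma~\ref{lem:coheir} there are $\sigma'\in\Gal(F_{AC})$ extending $\sigma_A,\sigma_C$ and $\sigma''\in\Gal(F_{BC})$ extending $\sigma_B,\sigma_C$.
By independence $\sigma_A,\sigma_B,\sigma_C$ have a common extension to $\Omega$.
By \eqref{eq:prod} we can adjust it so that it extends $\sigma,\sigma',\sigma''$.
It then fixes $F$.
So every $\sigma\in\Gal(F_{AB})$ fixes $F\cap\ov{AB}$, which proves the claim.
The same argument applies to the other two pairs.

By the claim and Proposition~\ref{prop:triangle}, a point of $X^\circ(F)$ would be defined over one of $F_{AB},F_{BC},F_{AC}$.
These are isomorphic over $K_0$ to subfields of $\Kk$, so $X^\circ(F)=\emptyset$.
By Fact~\ref{fact:JY}(2), $F$ is relatively algebraically closed in a small model $K'$ of $\xf$, and then so are $F_{AB},F_{BC},F_{AC}$.
By Fact~\ref{fact:JY}(1) we may embed $K'$ elementarily into $\Kk$ over $F_{BC}$, and $\varphi_0,\varphi_1$ are elementary on $\acl(A_0B),\acl(A_1C)$.
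Thus $bc_0\equiv_Mb_0c_0$ and $bc_1\equiv_Mb_1c_1$.
\end{proof}

\section{Proof of Theorem~\ref{thm:meas}}

The plan is to attach $L$-series to curves using the measure, and to show that they have no zeros by averaging over translates.
Amplification by averaging goes back to Davenport's work on character sums~\cite{davenport} and to Linnik's large sieve.
The positivity argument is in the tradition of Landau and Rankin, and the last step adapts F.~K.~Schmidt's proof that curves over finite fields have divisors of degree one.

\subsection{The measure}
In a measurable structure each nonempty definable set has a dimension in $\mathbb N$ and a measure in $\mathbb R_{>0}$.
This pair takes finitely many values in each definable family and depends definably on the parameter.
Finite sets have dimension $0$ and counting measure.
For a definable surjection whose fibres all have the same dimension and measure, dimensions add and measures multiply.
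Fact~\ref{fact:scanlon} is due to Scanlon, see \cite[Section 5]{MS}.

\begin{fact}\label{fact:scanlon}
An infinite field definable in a measurable structure is perfect and has absolute Galois group $\widehat\Zz$.
\end{fact}

Fix such a field $K$ and a topological generator $\sigma$ of $\Gal(K)$.
Let $K_k$ be the extension of degree $k$.
Let $e>0$ be the dimension of the definable set $K$ and $c$ its measure.
If $V$ is a $d$-dimensional $K$-variety then $V(K)$ has dimension at most $ed$, by Noether normalization.
Give a definable $S\subseteq V(K)$ the mass $c^{-d}$ times its measure if its dimension is $ed$, and mass $0$ otherwise.

All integrals below are of finite-valued definable functions with respect to this mass.
Affine spaces have mass $1$, subvarieties of smaller dimension are null, translations preserve mass, and Fubini's theorem holds.
We regard $V(K_k)$ as the set of $K$-points of a Weil restriction.
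This agrees with the mass obtained by starting from the definable field $K_k$.

\subsection{$L$-series}
In this section a \textbf{curve} is smooth, affine, and geometrically integral.
Let $U$ be a curve and $Y\to U$ an \'etale Galois cover by a curve, with constant abelian group $G$.
For $x\in U(K_k)$ let $\Fr_k(x)\in G$ be the element by which $\sigma^k$ acts on the fibre over $x$.
This defines $\Fr$ on closed points, and by multiplicativity on divisors.
For a complex character $\chi$ of $G$ put
\[
S_k(\chi)=\int_{U(K_k)}\chi(\Fr_k x),\qquad
L(\chi,T)=\sum_{n\ge0}T^n\int_{(\Sym^nU)(K)}\chi(\Fr D).
\]
For the trivial character we write $N_k(U)$ and $Z_U(T)$.
Then
\begin{equation}\label{eq:exp}
L(\chi,T)=\exp\sum_{k\ge1}S_k(\chi)T^k/k.
\end{equation}
Indeed, non-reduced divisors are null, as are the points of $U(K_k)$ of degree less than $k$.
The reduced divisors with $c_k$ closed points of each degree $k$ are the image of a conull subset of $\prod_kU(K_k)^{c_k}$, under a map whose fibres have size $\prod_kk^{c_k}c_k!$.

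Let $g$ be the genus of the completion of $U$.
Let $\mm$ be an effective $K$-rational divisor whose support is the complement of $U$, and $J_\mm$ the generalized Jacobian.
For Fact~\ref{fact:cft} see \cite[Chapters V and VI]{serre-cft}.

\begin{fact}\label{fact:cft}\quad
\begin{enumerate}
\item Let $D_0$ be a $K$-rational divisor on $U$ of degree $n\ge2g-1+\deg\mm$.
The fibres of $\Sym^nU\to J_\mm$, $D\mapsto[D-D_0]$, over $K$-points are affine spaces of dimension $n-\dim J_\mm$.
\item Suppose $P\in U(K)$ splits completely in $Y$.
For large enough $\mm$, called a modulus for the cover, $Y\to U$ is the pullback along $x\mapsto[x-P]$ of a separable isogeny onto $J_\mm$ with constant kernel $G$.
A modulus pulls back to a modulus under a finite map of complete curves.
\end{enumerate}
\end{fact}

Let $I$ be the greatest common divisor of the degrees of the closed points of $U$.
The coefficient of $T^n$ in $Z_U$ vanishes if $I\nmid n$.
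By (1) it equals the mass of $J_\mm(K)$ for all large multiples $n$ of $I$.
So
\begin{equation}\label{eq:zeta}
Z_U(T)=Q(T^I)/(1-T^I)\quad\text{for a polynomial $Q$ with $Q(0)=1$.}
\end{equation}

\begin{lemma}\label{lem:poly}
In the situation of Fact~\ref{fact:cft}(2), if $\chi\ne1$ then $L(\chi,T)$ is a polynomial of degree less than $2g+\deg\mm$.
\end{lemma}

\begin{proof}
The connecting map of the isogeny, evaluated at $\sigma$, is a homomorphism $\delta\colon J_\mm(K)\to G$ with $\Fr D=\delta[D-(\deg D)P]$.
For $n\ge2g-1+\deg\mm$ the coefficient of $T^n$ is therefore $\int_{J_\mm(K)}\chi\circ\delta$.
By translation invariance this vanishes unless $\chi\circ\delta$ is trivial and $J_\mm(K)$ has positive mass.
Suppose both of these hold.
Then $Z_U$ has a pole at $T=1$.
Also, every closed point of $U$ splits completely in $Y'=Y/\ker\chi$, which has degree $d>1$ over $U$.
So $N_k(Y')=dN_k(U)$ for all $k$, and $Z_{Y'}=Z_U^{\,d}$ has a multiple pole.
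This contradicts \eqref{eq:zeta} for $Y'$.
\end{proof}

\subsection{Averaging over translates}
Let $Y\to\Pp^1\setminus\Sigma$ be an \'etale Galois cover by a curve, with constant group $\Gamma$.
We assume that $\Sigma$ is finite and nonempty, that $\infty\notin\Sigma$, and that $\infty$ splits completely.

\begin{proposition}\label{prop:cancel}
Let $G\le\Gamma$ be abelian, $U=Y/G$, and $\chi\ne1$ a character of $G$.
Then $S_k(\chi)=0$ for all $k\geq1$.
\end{proposition}

\begin{proof}
Let $\rho\colon U\to\Pp^1$ be the induced map, and fix a modulus $\mm$ for $Y\to U$.
For all but finitely many $a\in K$, the sets $\Sigma$ and $\Sigma+a$ are disjoint over $\ov K$.
For such $a$ let
\[
U_a=\{(x,x')\in U\times U:\rho(x')=\rho(x)+a\},
\]
and let $Y_a\subseteq Y\times Y$ be its preimage.
Since $\Pp^1_{\ov K}$ is simply connected, two Galois covers with disjoint branch loci are linearly disjoint.
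So $Y_a\to U_a$ is a cover of curves with group $G\times G$.
Its points above $\infty$ are rational, the genus of $U_a$ is independent of $a$, and the sum of the two pullbacks of $\mm$ is a modulus whose degree is independent of $a$.

Let $\chi_a$ be the character $(h,h')\mapsto\chi(h)\ov{\chi(h')}$ for this cover.
By Lemma~\ref{lem:poly} the $L(\chi_a,T)$ are polynomials of bounded degree.
Each coefficient is a finite-valued definable function of $a$, so only finitely many polynomials occur.
Factoring them and using \eqref{eq:exp}, we find finitely many reals $w_j>0$ and complex numbers $\gamma_j\ne0$, independent of $k$, such that
\begin{equation}\label{eq:avg}
\int_{a\in K}S_k(\chi_a)=-\sum_jw_j\gamma_j^k\qquad(k\ge1).
\end{equation}

Now fix $k$.
For $t\in K_k$ let $f(t)$ be the sum of $\chi(\Fr_kx)$ over those $x\in U(K_k)$ with $\rho(x)=t$.
Then $S_k(\chi)=\int f$ and $S_k(\chi_a)=\int_{t}f(t)\ov{f(t+a)}$.
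Fubini's theorem, translation invariance, and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:pos}
\int_{a\in K}S_k(\chi_a)=\int_{t\in K_k}\Bigl|\int_{a\in K}f(t+a)\Bigr|^2\ \ge\ |S_k(\chi)|^2.
\end{equation}
By Dirichlet's approximation theorem there is $k\ge1$ such that every $\gamma_j^k$ has positive real part.
So \eqref{eq:avg} and \eqref{eq:pos} force the sum over $j$ to be empty.
Then \eqref{eq:pos} gives $S_k(\chi)=0$ for every $k$.
\end{proof}

\begin{corollary}\label{cor:one}
$N_k(Y/H)=1$ for every subgroup $H\le\Gamma$ and every $k\geq1$.
\end{corollary}

\begin{proof}
Fix $k$.
For $h\in\Gamma$ let $\nu(h)$ be the integral over $t\in K_k$ of the number of geometric points $y$ of $Y$ above $t$ with $\sigma^ky=hy$.
For each $t\notin\Sigma$ these numbers sum to $|\Gamma|$, so $\sum_h\nu(h)=|\Gamma|$.
With $G=\langle h\rangle$, Proposition~\ref{prop:cancel} says that $\sum_{h'\in G}\chi(h')\nu(h')=0$ for all $\chi\ne1$.
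So $\nu(h)=\nu(1)$, and $\nu$ is identically $1$.
Finally $N_k(Y/H)=|H|^{-1}\sum_{h\in H}\nu(h)=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:meas}]
Let $U$ be any curve over $K$.
Choose a separable nonconstant function on $U$, unramified above $\infty$ on the completion, and take the Galois closure over $\ov K$.
Over some $K_{k_0}$ this exhibits $U$, up to finitely many points, as a quotient $Y/H$ of the kind above.
Corollary~\ref{cor:one} over $K_{k_0}$ shows that $N_k(U)=1$ whenever $k_0\mid k$.

With the notation of \eqref{eq:zeta}, write $Q(T^I)=\prod_{i=1}^{r}(1-\beta_iT)$, where $r=I\deg Q$ and each $\beta_i\ne0$.
If $k_0I\mid k$ then $1=N_k(U)=I-\sum_i\beta_i^k$.
So all power sums of the nonzero numbers $\beta_i^{k_0I}$ are equal to $I-1$.
By Vandermonde's determinant these numbers are all $1$ and $r=I-1$.
Since $I$ divides $r$ we get $I=1$ and $r=0$.
Hence $N_1(U)=1$, and $U(K)$ is infinite.

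It suffices to check the $\pac$ property on curves \cite[Theorem 11.2.3]{FJ}, so $K$ is $\pac$.
By Fact~\ref{fact:scanlon} and Ax's theorem~\cite{ax}, $K$ is pseudofinite.
\end{proof}

\section{Additional remarks and results}

\subsection{Higher cohomological dimension}
It remains to prove the second part of Theorem~\ref{thm:diag}.
For $p=2$ the computation below is the familiar one for Pfister forms.

\begin{proof}[Proof of Theorem~\ref{thm:diag}(2)]
We have $k\ge2$, and $K$ is $\nsop_{2^k}$.
For $p=\Chara(K)$ the $p$-cohomological dimension is always at most $1$, so fix a prime $p\ne\Chara(K)$.
By the norm residue theorem~\cite{voevodsky}, it is enough to show that $K^M_k(F)/p=0$ for every finite extension $F$ of $K$.

Fix $a_1,\ldots,a_k\in F^*$ and compute with symbols modulo $p$.
Let $q_0=x^p$ and $q_j=q_{j-1}\perp(-a_j)q_{j-1}$, so $q_j$ is a diagonal form of degree $p$ in $2^j$ variables.
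We show by induction that $\{a_1,\ldots,a_j,y\}=0$ for every nonzero value $y$ of $q_j$.
This is clear for $j=0$.
Otherwise write $y=y_0-a_jy_1$ with $y_0,y_1$ values of $q_{j-1}$.
If $y_0y_1=0$, use the inductive hypothesis and $\{a_j,-a_j\}=0$.
If not, put $z=y_1/y_0$.
By induction $\{a_1,\ldots,a_{j-1}\}$ annihilates $y_0$ and $z$, so
\[
\{a_1,\ldots,a_j,y\}=\{a_1,\ldots,a_{j-1},a_jz,1-a_jz\}=0.
\]

By part (1), $q_k$ has a nontrivial zero over $F$.
Let $j\ge1$ be least such that $q_j$ has one.
Then $a_j$ is a quotient of nonzero values of $q_{j-1}$.
So $\{a_1,\ldots,a_j\}=0$, and hence $\{a_1,\ldots,a_k\}=0$.
\end{proof}

\subsection{Fermat curves}
By Theorem~\ref{thm:diag}(1), a large field of characteristic zero has $\sop_3$ as soon as some curve $\alpha x^m+\beta y^m+\gamma z^m=0$, with $\alpha\beta\gamma\neq0$, has no point over it.
For example, all models of $\xf$ have $\sop_3$ when $X$ is $x^4+y^4+z^4=0$.
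So the conjecture of Johnson and Ye is true for these curves, and the non-Fermat hypothesis cannot be dropped from Theorem~\ref{thm:nsop1}.

\end{document}
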